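\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\sB}{\mathsf B}
\newcommand{\sz}{\mathsf z}
\newcommand{\ff}{\mathsf f}
\newcommand{\fg}{\mathsf g}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
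\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Rapid mixing at every temperature]{Rapid mixing of Langevin-like spin glass dynamics\\ at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spherical $p$-spin model with fully asymmetric Gaussian disorder. Its Langevin-like dynamics is not reversible, and no formula is known for its stationary law. Physicists have predicted since the 1980's that such asymmetry removes the glass phase, while rigorous work has dealt with bounded time intervals or with the limiting mean-field equations. We prove a strong form of the prediction for all large even $p$. At every positive temperature and from every initial state, the dynamics mixes in total variation in time $O(\log N)$, and its stationary law satisfies a dimension-free Poincar\'e inequality. With symmetric disorder, the mixing time at low temperature is exponential in $N$. The proof shows that tangent vectors contract once they are conditioned on the endpoint of the trajectory.
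\end{abstract}

\maketitle

\section{Introduction}

Consider the spherical $p$-spin model with asymmetric disorder, studied by Cugliandolo et al.~\cite{CKLP} as a relative of the neural network dynamics of Hertz et al.~\cite{HGS} and Crisanti and Sompolinsky~\cite{CS}. This is the diffusion on the unit sphere $\S\subset\R^N$ given by
\begin{equation}\label{eq:main}
dX_t=\beta\,\mathsf T_{X_t}f(X_t)\,dt-\Big(1-\frac1N\Big)X_t\,dt+\sqrt{\frac2N}\,\mathsf T_{X_t}\,dB_t\,,
\end{equation}
where $B_t$ is $N$-dimensional Brownian motion, $\mathsf T_x$ is the projection onto $x^\perp$, $\beta>0$ is the inverse temperature, and
\[
f_i(x)=\frac1{\sqrt N}\sum_{j_1,\ldots,j_{p-1}=1}^N J_{ij_1\ldots j_{p-1}}x_{j_1}\cdots x_{j_{p-1}}
\]
for quenched i.i.d.\ standard Gaussian variables $J_{ij_1\ldots j_{p-1}}$. The spins are the coordinates of $\sqrt N X_t$, and each of them moves by order one in unit time. We write $P_t$ for the semigroup and $\pi$ for the stationary law. Both depend on ${\bf J}$.

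If ${\bf J}$ were symmetric in all $p$ indices, then $f$ would be a gradient and \eqref{eq:main} would be the Langevin dynamics of a spin glass. That dynamics mixes rapidly at high temperature, but at low temperature its spectral gap is exponentially small~\cite{BJ,GJ}; see also \cite{Sellke} for the Sherrington--Kirkpatrick (\textsc{sk}) model. The central claim of \cite{HGS,CS,CKLP} is that asymmetry changes this: a fully asymmetric system should have no glass phase at any positive temperature.

Rigorous work on asymmetric models has mostly let $N\to\infty$ on a fixed time interval. For the soft-spin \textsc{sk} model, Ben Arous and Guionnet~\cite{BG,Guionnet} identified the limit, Dembo, Lubetzky and Zeitouni~\cite{DLZ} showed that it does not depend on the law of the disorder (see also \cite{DG}), and Arnese and Hu~\cite{AH} obtained rates of convergence. The limiting equations of related models have been studied at long times under a contraction hypothesis~\cite{FTC}, and at high temperature or for $p=2$~\cite{AB}. Such results cannot exclude metastable states, which may be invisible from a random start and in bounded time. For \eqref{eq:main} at low temperature we know of no bound on the mixing time better than the trivial $e^{O(N)}$.

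The usual tools do not apply here. The law $\pi$ is not explicit and there is no detailed balance. The drift has exponentially many equilibria on average~\cite{Fyodorov}. For large $\beta$ the motion is expected to be chaotic~\cite{SCS,CKLP}, so that two copies driven by the same noise move apart. Our main result is that the dynamics nevertheless mixes as fast as $N$ independent spins do. Below, $\|F\|_{C^2}=\max_{k\le2}\sup_{|x|\le2}\|\nabla^kF(x)\|$, using the norms of multilinear maps.

\begin{theorem}\label{thm:main}
There is $p_0$ such that for every even $p\ge p_0$ and every $\beta>0$ there are $C,\delta>0$ with the following property. For all large $N$, with probability at least $1-2e^{-N/2}$ over ${\bf J}$, for all $t\ge0$ and all smooth $\phi:\S\to\R$,
\begin{align}
|\nabla P_t\phi|^2&\le Ce^{-t/C}\,P_t|\nabla\phi|^2\,,\label{eq:grad}\\
\sup_{x\in\S}\|P_t(x,\cdot)-\pi\|_{\rm TV}&\le C\sqrt N\,e^{-t/C}\,,\label{eq:tv}\\
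\Var_\pi(\phi)&\le \frac CN\int|\nabla\phi|^2\,d\pi\,.\label{eq:poincare}
\end{align}
On the same event, these bounds also hold when $f$ is replaced in \eqref{eq:main} by any smooth $F$ with $\|F-f\|_{C^2}\le\delta$.
\end{theorem}

Thus the worst-case mixing time is $O(\log N)$, and by \eqref{eq:poincare} the variance of $P_t\phi$ under $\pi$ decays at a rate independent of $N$. The field $F$ may depend on ${\bf J}$. For example, one may add a small symmetric part, a small external field, or weak interactions of other orders.

\begin{remark}\label{rem:scope}
The size and the parity of $p$ are used only in Lemma~\ref{lem:forget}, which rules out trapping near an exceptional initial state. We expect the theorem to hold for all $p\ge3$, but do not prove this. We do not treat non-Gaussian disorder or the soft-spin model of \cite{BG,DLZ}, and the dependence of $C$ on $\beta$ is not explicit.
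\end{remark}

Our approach starts from the identity $\nabla_vP_T\phi(x)=\E\ip{\nabla\phi(X_T)}{\nabla_vX_T}$. The tangent vector $\nabla_vX_T$ may be large, but only its conditional mean given $X_T$ matters. The law of the trajectory given $X_T$ is the posterior of an inference problem, which we do not solve. We use only that $X_T$ carries $O(N)$ nats of information, however large $T$ is. At most times, two samples from the posterior are therefore nearly orthogonal, and Gaussian integration by parts shows that the Jacobian of $f$ then averages out. What remains are the overlaps of the tangent vector with the trajectory itself. These solve a linearized mean-field equation, which we show to be stable. The worst-case choice of $(x,v)$ is handled by resampling the disorder outside a subspace of small dimension.

\begin{remark}\label{rem:credit}
Several ingredients come from elsewhere. Elworthy and Yor~\cite{EY} conditioned the derivative flow on the whole trajectory, whereas we condition on its endpoint. The resampling step is in the spirit of Subag's approach to the \textsc{tap} free energy~\cite{Subag}, and Lemma~\ref{lem:iso} is Bolthausen's conditioning argument~\cite{Bolthausen}. Weak side information is a standard way to make overlaps concentrate~\cite{Barbier}, and continuity of entropy in the Wasserstein distance appears in~\cite{PW}. The stationary covariance and its Schr\"odinger operator go back to \cite{SCS,CKLP}. The Lyapunov functional of Lemma~\ref{lem:conv} is modeled on the one for blow-up in semilinear wave equations~\cite{AM}.
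\end{remark}

In Section~\ref{sec:main} we deduce Theorem~\ref{thm:main} from Propositions~\ref{prop:resample} and~\ref{prop:tame}. The first of these is proved in Section~\ref{sec:resample}. Section~\ref{sec:limit} analyzes the mean-field limit of the resampled model, and Section~\ref{sec:posterior} uses that analysis to prove the second.

\section{Proof of Theorem~\ref{thm:main}: conditioned tangent vectors}\label{sec:main}

Set $n=p-1$, $\Phi(x)=x^{\otimes n}$ and $\sB_t=B_t/\sqrt N$. Then $f=G\Phi$, where $G={\bf J}/\sqrt N$ is viewed as a linear map from $(\R^N)^{\otimes n}$ to $\R^N$. We write $\|G\|_\HS$ for its Hilbert--Schmidt norm and $\|G\|=\sup_{x\in\S}|G\Phi(x)|$. Dudley's bound gives $\E\|G\|\le a-1$ for some $a=O(\sqrt{\log n})$, so that $\P(\|G\|>a)\le e^{-N/2}$. We choose $p_0\ge6$ such that
\begin{equation}\label{eq:p0}
e^{2/\sqrt n}\le1+\frac1{2(a+1)^2}\qquad\text{for all }n\ge p_0-1\,.
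\end{equation}
Hereafter $K$ denotes constants that depend only on $p$ and $\beta$, and $K_T$ may also depend on $T$. By polarization, $\|f\|_{C^2}\le K\|G\|$.

For a smooth force field $F$, let $X$ solve \eqref{eq:main} with $F$ in place of $f$ and with $X_0=x$. Put $b(y)=\beta F(y)-(1+\beta\ip y{F(y)})y$. Given a unit vector $v\perp x$, let $w$ solve $w_t'=\nabla b(X_t)w_t$ with $w_0=v$, that is,
\begin{equation}\label{eq:w}
w_t'=\beta\nabla F(X_t)w_t-\mu^N_tw_t-\ell^N_tX_t\,,
\end{equation}
where $\mu^N_t=1+\beta\ip{X_t}{F(X_t)}$ and $\ell^N_t=\beta\ip{w_t}{F(X_t)}+\beta\ip{X_t}{\nabla F(X_t)w_t}$. When $F=G\Phi$ we have $\nabla F(X_t)w_t=G\sz_t$ for the tensor $\sz_t=\Phi'(X_t)w_t$. Let $\cF_t$ be the filtration of the path. We first collect some routine estimates.

\begin{lemma}\label{lem:basic}
Suppose $\|F\|_{C^2}\le K$. Then $|w_t|\le e^{Kt}$, and the following hold for $t\le T$.
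\begin{enumerate}[\rm(a)]
\item $\E|w_t-\nabla_vX_t|^2\le K_T/N$. In particular $\E\ip{w_t}{X_t}^2\le K_T/N$.
\item Up to an error $K_T/\sqrt N$ in $L^2$, the pair $(X_t,w_t)$ is a $K_T$-Lipschitz function of $\sB$ (Cameron--Martin norm) and, when $F=G\Phi$ with $\|G\|\le2a$, of $G$ (Hilbert--Schmidt norm). In particular, for fixed $F$, the covariances of $X_t$ and $w_t$ have operator norm at most $K_T/N$.
\item Let $\mathbb Q$ be another law on paths, and let $N\kappa(t)$ be its relative entropy on $\cF_t$ with respect to the law of $X$. Then, for $l\le t$,
\[
\E_{\mathbb Q}\big|\E_{\mathbb Q}[X_t\mid\cF_{t-l}]-\E[X_t\mid\cF_{t-l}]\big|^2\le K_l\,(\kappa(t)-\kappa(t-l))\,.
\]
\item The density of $P_1(x,\cdot)$ with respect to the uniform law has $L^2$ norm at most $e^{KN}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The process $X$ solves $dX=b(X)dt+\sqrt2\,d\sB$, up to the drift $X/N$ and the martingale $\sqrt2\int X\ip X{d\sB}$. This martingale is $O(N^{-1/2})$, as are the noise terms in the equation for $\nabla_vX$. Truncating $b$ away from $\S$, Gronwall's lemma and the Gaussian Poincar\'e inequality give (a) and (b). Under $\mathbb Q$ the noise has an adapted drift whose energy is bounded by the relative entropy. Comparing with the solution from which this drift is removed on $[t-l,t]$ gives (c), as in \cite{DGW}. Finally, by Girsanov's theorem and Cauchy--Schwarz, $|P_1\phi|^2\le e^{KN}P^0_1\phi^2$, where $P^0$ is the semigroup at $\beta=0$. The kernel of $P_1^0$ is at most $e^{KN}$, which gives (d).
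\end{proof}

We wish to bound $\E|\E[w_T\mid X_T]|^2$. This quantity need not be stable under perturbations, so we regularize it. Fix $T\ge1$ and $s\in(0,1]$, let $\zeta\sim\mathcal N(0,I/N)$ be independent of all else, and set
\[
\Psi(r)=\E\big|\E[w_T\mid X_T,\sqrt r\,w_T+\zeta]\big|^2\,,\qquad \overline\Psi=\frac1s\int_0^s\Psi(r)\,dr\,.
\]
These are functions of $(F,x,v)$. Since $\Psi$ is non-decreasing, $\Psi(0)\le\overline\Psi\le\Psi(s)$.

\begin{lemma}\label{lem:cont}
For two systems $(F,x,v)$ and $(F^\circ,x^\circ,v^\circ)$ whose fields have $C^2$ norm at most $K$, and for any coupling of them,
\[
|\overline\Psi-\overline\Psi{}^\circ|\le K_Ts^{-1}\big(\E|X_T-X_T^\circ|^2+\E|w_T-w_T^\circ|^2\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $Y=\sqrt s\,w_T+\zeta$, and let $h$ denote differential entropy. The derivative of mutual information in the signal-to-noise ratio is half the minimal mean square error~\cite{GSV}. Hence
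\[
\overline\Psi=\E|w_T|^2-\frac2{sN}\big(h(X_T,Y)-h(X_T)-h(\zeta)\big)\,.
\]
On a manifold of non-negative Ricci curvature, the \textsc{hwi} inequality~\cite{OV} bounds the difference of two entropies by the $W_2$ distance times the square root of the larger Fisher information. So it suffices to show that the Fisher information of $(X_T,Y)$, and hence of $X_T$, is at most $K_TN^2$.

The $Y$ directions contribute at most $N^2$. For an antisymmetric matrix $A$, consider the law of $((e^{\theta tA/T}X_t)_{t\le T},Y)$. By Girsanov's theorem and \eqref{eq:w}, its Fisher information in $\theta$ at $\theta=0$ is at most
\[
K_TN\,\E\int_0^T\big(|AX_t|^2+|AF(X_t)|^2\big)\,dt\,.
\]
This also bounds the Fisher information of the marginal $(e^{\theta A}X_T,Y)$. Now sum over the generators $A_{ij}$ of rotations in coordinate planes. We have $\sum_{i<j}|A_{ij}y|^2=(N-1)|y|^2$, and the squared derivatives along the $A_{ij}$ add up to the squared gradient on $\S$. The bound follows.
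\end{proof}

The worst-case choice of $(x,v)$ will be replaced by a model of the following kind.

\begin{definition*}
Suppose that for infinitely many $N$ we are given a non-random pair $(x,v)$, a subspace $\cV\subset\R^N$ of dimension at most $(\log N)^2$, and a tensor $G^\parallel=G^\parallel\Pi$ with $\|G^\parallel\|\le a$. Here $\Pi=P_\cV^{\otimes n}$, and $P_\cV$ is the projection onto $\cV$. Let $G=G^\parallel+G^\perp$, where $G^\perp$ has the law of $N^{-1/2}{\bf J}(I-\Pi)$, and take $F=G\Phi$. This sequence of models is \emph{tame} if for every $t\ge0$,
\[
\dist(\E[X_t\mid G],\cV)+\dist(\E[w_t\mid G],\cV)\to0\quad\text{in probability.}
\]
\end{definition*}

By Jensen's inequality $\E\|G^\perp\|\le a-1$. So in such a model $\|G\|\le2a$ with probability at least $1-e^{-N/2}$, and $\|G\|$ has bounded exponential moments.

\begin{proposition}\label{prop:resample}
Fix $T$ and $s$. Suppose that in the original model
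\[
\P\Big(\|G\|\le a,\ \sup_{x,v}\overline\Psi>\tfrac14\Big)>e^{-N}
\]
for infinitely many $N$. Then there is a tame sequence with $\liminf\E\overline\Psi\ge\frac15$.
\end{proposition}

\begin{proposition}\label{prop:tame}
There exist $T$ and $s$ such that $\limsup\E\Psi(s)\le\frac1{10}$ for every tame sequence.
\end{proposition}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:main}}}]
Take $T,s$ from Proposition~\ref{prop:tame}. By Proposition~\ref{prop:resample}, for large $N$ we have $\|G\|\le a$ and $\sup_{x,v}\overline\Psi\le\frac14$ with probability at least $1-2e^{-N/2}$. On this event, if $\delta$ is small, Gronwall's lemma and Lemma~\ref{lem:cont} give $\sup_{x,v}\Psi(0)\le\frac13$ for every $F$ with $\|F-f\|_{C^2}\le\delta$. By Lemma~\ref{lem:basic}(a),
\[
\nabla_vP_T\phi(x)=\E\ip{\nabla\phi(X_T)}{\E[\nabla_vX_T\mid X_T]}\le\big(3^{-1/2}+o(1)\big)\big(P_T|\nabla\phi|^2(x)\big)^{1/2}.
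\]
Thus $|\nabla P_T\phi|^2\le\frac12P_T|\nabla\phi|^2$. For $t\le T$ the same bound holds with the factor $K_T$ in place of $\frac12$, and iterating gives \eqref{eq:grad}. Next,
\[
P_t\phi^2-(P_t\phi)^2=\frac2N\int_0^tP_u|\nabla P_{t-u}\phi|^2\,du\,.
\]
At $t=1$, this and \eqref{eq:grad} give $|\nabla P_1\phi|^2\le CN\|\phi\|_\infty^2$. Applying \eqref{eq:grad} to $P_1\phi$ then bounds the oscillation of $P_t\phi$, which yields \eqref{eq:tv} after enlarging $C$. Integrating the same identity against $\pi$, using \eqref{eq:grad} and letting $t\to\infty$, gives \eqref{eq:poincare}.
\end{proof}

\section{Proof of Proposition~\ref{prop:resample}}\label{sec:resample}

Let $d=\lfloor\log N\rfloor$. Fix a $1/d$-net of the pairs $(x,v)$, and a $1/d$-net $\mathcal N$ of the ball of radius $d^K$ in $\R^N$. Suppose $\|G\|\le a$ and $\overline\Psi>\frac14$ for some pair. By Lemma~\ref{lem:cont}, $\overline\Psi\ge\frac14-o(1)$ for some pair in the net. For that pair, let $\cV$ be spanned by the points of $\mathcal N$ closest to $\E[X_t\mid G]$ and $\E[w_t\mid G]$, for $t\in d^{-1}\mathbb Z\cap[0,\log d]$. Then $\dim\cV\le(\log N)^2$. These means have time derivatives at most $Ke^{Kt}$, so
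\begin{equation}\label{eq:near}
\dist(\E[X_t\mid G],\cV)+\dist(\E[w_t\mid G],\cV)\le Ke^{Kt}/d\qquad(t\le\log d)\,.
\end{equation}

There are at most $e^{\varrho N}$ possible triples $(x,v,\cV)$, where $\varrho=Kd\log^2d$. Hence, for one of them, the set $\mathcal A$ of tensors that satisfy $\|G\|\le a$, $\overline\Psi\ge\frac14-o(1)$ and \eqref{eq:near} has probability at least $e^{-(\varrho+1)N}$. By Fubini's theorem, the same lower bound holds conditionally on $G\Pi=G^\parallel$ for some $G^\parallel$, and necessarily $\|G^\parallel\|\le a$. We claim that this $(x,v,\cV,G^\parallel)$ is as required.

Let $G=G^\parallel+G^\perp$ with a fresh $G^\perp$, whose entries have variance $1/N$. By Gaussian concentration, with probability tending to one we have $\|G\|\le2a$ and there is $G^\circ\in\mathcal A$ such that $H=G-G^\circ$ satisfies
\[
H\Pi=0\,,\qquad\|H\|_\HS^2\le K\varrho\,.
\]
Fix such $G$ and $G^\circ$, and a horizon $T'$. Let $(X^\circ,w^\circ)$ be the process with disorder $G^\circ$. For $t\le T'$, let $\mathsf u$ be either $(I-\Pi)\Phi(X_t^\circ)$ or $(I-\Pi)\sz_t^\circ$, and let $\hat{\mathsf u}$ come from an independent run $(\hat X^\circ,\hat w^\circ)$ with the same disorder. Then
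\[
\E|H\mathsf u|^2\le\|H\|_\HS^2\,\|\E[\mathsf u\otimes\mathsf u]\|_{\rm op}\le\|H\|_\HS^2\,\big(\E\ip{\mathsf u}{\hat{\mathsf u}}^2\big)^{1/2}.
\]
The inner product $\ip{\mathsf u}{\hat{\mathsf u}}$ is the difference between a polynomial in the overlaps $\ip y{\hat y}$ and the same polynomial in the overlaps $\ip{P_\cV y}{\hat y}$, where $y\in\{X_t^\circ,w_t^\circ\}$ and $\hat y\in\{\hat X_t^\circ,\hat w_t^\circ\}$. It is therefore at most $K_{T'}\sum|\ip{(I-P_\cV)y}{\hat y}|$ in absolute value. By \eqref{eq:near} and Lemma~\ref{lem:basic}(b), each term here has $L^2$ norm at most $K_{T'}(d^{-2}+N^{-1/2})$. Consequently,
\[
\E|H\Phi(X^\circ_t)|^2+\E|H\sz^\circ_t|^2\le K_{T'}\,\varrho\,(d^{-2}+N^{-1/2})\to0\,.
\]
Drive $(X,w)$ and $(X^\circ,w^\circ)$ by the same noise. The last display bounds the difference of their drifts along the second process, so by Gronwall's lemma $\E|X_t-X_t^\circ|^2+\E|w_t-w_t^\circ|^2\to0$, uniformly in $t\le T'$. Tameness now follows from \eqref{eq:near}. By Lemma~\ref{lem:cont}, $\overline\Psi\ge\frac15$ with probability tending to one. \qed

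\section{The mean-field limit of a tame sequence}\label{sec:limit}

Fix a tame sequence. Limits are in probability over both $G^\perp$ and the noise. We allow finitely many copies of $(X,w)$ with the same $G$, whose Brownian motions agree up to a fixed time and are independent afterwards. We also allow solutions of \eqref{eq:w} started at a fixed time from an independent $\mathcal N(0,I/N)$ vector, which we count as part of the noise. The tensors $\Phi(X_t)$ and $\sz_t$ of these processes are called \emph{inputs}.

\begin{lemma}\label{lem:iso}
For inputs $\mathsf u,\mathsf u'$ we have $\ip{G^\perp\mathsf u}{G^\perp\mathsf u'}-\ip{(I-\Pi)\mathsf u}{\mathsf u'}\to0$. Moreover, the projection of $G^\perp\mathsf u$ onto any subspace of dimension $o(N)$ that depends only on the noise tends to zero.
\end{lemma}

\begin{proof}
Replace the equations by Euler schemes with a fixed step. By Gronwall's lemma, this changes the inputs and their images under $G^\perp$ by an amount that vanishes with the step, as $N\to\infty$. The scheme applies $G^\perp$ to finitely many inputs, each determined by the noise and by the images of the earlier ones. Orthonormalize the tensors $(I-\Pi)\mathsf u$ in this order. Given the noise and the earlier images, each new basis tensor has an $\mathcal N(0,I/N)$ image. These images are thus i.i.d.\ and independent of the noise, and the law of large numbers gives both claims.
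\end{proof}

By Lemma~\ref{lem:basic}(b), overlaps concentrate around their means, and $P_\cV X_t$ and $P_\cV w_t$ concentrate around
\[
m_t=\E P_\cV X_t\,,\qquad v_t=\E P_\cV w_t\,.
\]
Hence $G^\parallel\Phi(X_t)$ and $G^\parallel\sz_t$ concentrate around $\ff_t=G^\parallel\Phi(m_t)$ and $\fg_t=G^\parallel\Phi'(m_t)v_t$, which satisfy
\[
|\ff_t|\le a|m_t|^n\,,\qquad|\fg_t|\le K|m_t|^{n-1}|v_t|\,.
\]
All these quantities are equicontinuous in time. We pass to a subsequence along which their inner products converge, and realize the limits of the non-random vectors in a Hilbert space, keeping the same names. Let $\mu_t,\ell_t$ be the limits of $\mu^N_t,\ell^N_t$, and put
\[
C(t,u)=\lim\ip{X_t}{X_u}\,,\quad L(t,u)=\lim\ip{w_t}{X_u}\,,\quad Q(t,u)=\ip{m_t}{m_u}\,,\quad R(t,u)=e^{-\int_u^t\mu}\,.
\]
Note that $C(t,t)=1$, $L(t,t)=0$, $|\mu_t|\le K$ and $|\ell_t|\le Ke^{Kt}$. All bounds below are uniform over tame sequences and over such subsequences.

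Duhamel's formula gives
\begin{equation}\label{eq:duhamel}
X_t=\hat m_t+\int_0^tR(t,u)\big(\beta G^\perp\Phi(X_u)\,du+\sqrt2\,d\sB_u\big)+o(1)\,,
\end{equation}
where $\hat m_t=R(t,0)x+\beta\int_0^tR(t,u)\ff_u\,du$. By Lemma~\ref{lem:iso}, the integral in \eqref{eq:duhamel} is asymptotically orthogonal to $\cV+\R\hat m_t$. So $P_\cV\hat m_t=m_t+o(1)$, and by tameness
\[
|(I-P_\cV)\hat m_t|^2=\ip{\E[X_t\mid G]}{(I-P_\cV)\hat m_t}+o(1)\to0\,.
\]
Thus $\hat m=m$ in the limit. Taking inner products in \eqref{eq:duhamel} and \eqref{eq:w} and using Lemma~\ref{lem:iso}, we find that $m'=-\mu m+\beta\ff$, that $v'=-\mu v-\ell m+\beta P_\cV\fg$, and that
\begin{align}
\mu_t={}&1+\beta\ip{m_t}{\ff_t}+\beta^2\int_0^tR(t,r)\,[C^n-Q^n](t,r)\,dr\,,\label{eq:mu}\\
[C-Q](t,u)={}&2\int_0^{t\wedge u}\!R(t,r)R(u,r)\,dr+\beta^2\int_0^t\!\!\int_0^uR(t,r)R(u,r')\,[C^n-Q^n](r,r')\,dr'dr\,,\label{eq:C}\\
\partial_tL(t,u)={}&-\mu_tL(t,u)-\ell_tC(t,u)+\beta\ip{\fg_t}{m_u}\notag\\
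&+n\beta^2\int_0^uR(u,r)\big[C(t,r)^{n-1}L(t,r)-Q(t,r)^{n-1}\ip{v_t}{m_r}\big]\,dr\,,\label{eq:L}
\end{align}
with $L(0,u)=\ip{v_0}{m_u}$. In the same way,
\begin{equation}\label{eq:resp}
\lim\ip{w_t}{\sB_u}=-\sqrt2\int_0^{u\wedge t}R(t,r)\Big(\int_r^t\ell\Big)\,dr\,,\qquad\lim\frac1N\tr M_{t,u}=R(t,u)\,,
\end{equation}
where $M_{t,u}$ is the propagator of \eqref{eq:w}. For the second limit, write the normalized trace as $\ip\gamma{M_{t,u}\gamma}+o(1)$ with an independent $\gamma\sim\mathcal N(0,I/N)$, and use Duhamel's formula. The vector $\gamma$ is asymptotically orthogonal to $X_r$, to the images of inputs under $G^\perp$, and to the range of $G^\parallel$, which has dimension $o(N)$.

We first show that the dynamics forgets its state, however that state was chosen.

\begin{lemma}\label{lem:forget}
For $t\ge t_0\ge0$, the norm $|\E[X_t\mid G,\cF_{t_0}]|$ converges to a constant that is at most $Ke^{-(t-t_0)}$. Moreover, for $t\ge u$,
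\[
|m_t|\le Ke^{-t}\,,\qquad\mu_t\ge1-Ke^{-t}\,,\qquad R(t,u)+|C(t,u)|\le Ke^{-(t-u)}\,.
\]
\end{lemma}

\begin{proof}
Take two copies $X^1,X^2$ that branch at time $t_0$, and let $\tilde Q(t,u)=\lim\ip{X^1_t}{X^2_u}$ for $t,u\ge t_0$. This is the limiting Gram kernel of $\tilde m_t=\E[X_t\mid G,\cF_{t_0}]$, and $\tilde Q=Q$ when $t_0=0$. In the limit, $|\tilde m_{t_0}|=1$ and $\tilde m'=-\mu\tilde m+\beta\tilde\ff$, where by Lemma~\ref{lem:iso},
\[
|\tilde\ff_t|^2=\lim\ip{f(X^1_t)}{f(X^2_t)}=|\ff_t|^2+|\tilde m_t|^{2n}-|m_t|^{2n}\le A^2|\tilde m_t|^{2n}\,,\qquad A=a+1\,.
\]
Applying Duhamel's formula to $X^1-X^2$ shows that $c=C-\tilde Q$ solves \eqref{eq:C}, with $\tilde Q$ in place of $Q$ and all integrals starting at $t_0$. Since $n$ is odd, $C^n-\tilde Q^n$ is a bounded non-negative multiple of $c$, so $c\ge0$ by iteration.

Let $\Lambda_t=\int_{t_0}^t\mu$, $M_t=e^{\Lambda_t}\tilde m_t$ and $k(t,u)=e^{\Lambda_t+\Lambda_u}c(t,u)$. Then
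\[
k(t,u)=2\int_{t_0}^{t\wedge u}e^{2\Lambda_r}dr+\beta^2\int_{t_0}^t\!\int_{t_0}^ue^{\Lambda_r+\Lambda_{r'}}[C^n-\tilde Q^n](r,r')\,dr'dr\,,
\]
so $k$ is non-decreasing in each variable. Cut $[t_0,\infty)$ at times $t_0<t_1<\cdots$ with
\[
\beta\int_{t_j}^{t_{j+1}}|\tilde m_r|^{n-1}dr=\frac1{A\sqrt n}\,,
\]
where the last block may be infinite and incomplete. We have $|M'|\le\beta A|\tilde m|^{n-1}|M|$. Within a block, both $\log|M|$ and the direction of $M$ therefore change by at most $1/\sqrt n$. As $\cos^{n-1}(1/\sqrt n)\ge\frac12$, convexity gives, for $r,r'$ in the $j$-th block,
\[
e^{\Lambda_r+\Lambda_{r'}}[C^n-\tilde Q^n](r,r')\ge n\,\tilde Q(r,r')^{n-1}k(r,r')\ge\frac n2\,|\tilde m_r|^{n-1}|\tilde m_{r'}|^{n-1}k(t_j,t_j)\,.
\]
Put $\rho(t)=k(t,t)/|M_t|^2=|\tilde m_t|^{-2}-1$. Since $e^{2\Lambda_r}\ge|M_r|^2$, we obtain
\begin{align*}
\rho(t)&\ge e^{-2/\sqrt n}\big(\rho(t_j)+2(t-t_j)\big)\qquad\text{for }t_j\le t<t_{j+1}\,,\\
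\rho(t_{j+1})&\ge e^{-2/\sqrt n}\Big(\Big(1+\frac1{2A^2}\Big)\rho(t_j)+2(t_{j+1}-t_j)\Big)\,.
\end{align*}
By \eqref{eq:p0}, $\rho(t_j)\ge t_j-t_0$ for all $j$, and hence $\rho(t)\ge(t-t_0)/2$ for all $t$. In particular, $\int|\tilde m|^{n-1}\le K$.

At $t_0=0$, \eqref{eq:mu} and $c\ge0$ give $\mu_t\ge1-\beta a|m_t|^{n+1}$. So $(1-\mu)_+$ has integral at most $K$, which bounds $R$. For any $t_0$, it follows that
\[
|\tilde m_t|\le R(t,t_0)\exp\Big(\beta A\int|\tilde m|^{n-1}\Big)\le Ke^{-(t-t_0)}\,.
\]
The remaining bounds follow, since $|C(t,t_0)|\le|\tilde m_t|$.
\end{proof}

Let $\mu_*=(1+2\beta^2/(n+1))^{1/2}$, and let $C_*$ be the even function on $\R$ with $C_*(0)=1$ and
\[
C_*'=-\Big(\mu_*^2C_*^2-\frac{2\beta^2}{n+1}C_*^{n+1}\Big)^{1/2}\quad\text{on }(0,\infty)\,.
\]
It is positive, it decays exponentially, $C_*'(0\pm)=\mp1$, and $C_*''=\mu_*^2C_*-\beta^2C_*^n$ away from zero. From now on we extend $C(t,u)$, $L(t,u)$ and $m_u$ to $u<0$ as $e^u$ times their values at $u=0$.

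\begin{lemma}\label{lem:conv}
As $t\to\infty$, we have $\mu_t\to\mu_*$ and $C(t,t-\cdot)\to C_*$ in $H^1(\R)$, uniformly over tame sequences.
\end{lemma}

\begin{proof}
By \eqref{eq:C}, for $u\ge0$,
\[
(\partial_u+\mu_u)C(t,u)=\beta\ip{m_t}{\ff_u}+2R(t,u)\mathbf 1_{u<t}+\beta^2\int_0^tR(t,r)[C^n-Q^n](r,u)\,dr\,,
\]
which is at most $Ke^{-|t-u|}$ in absolute value. Take any sequence of limits $(C,\mu)$, and shift them by times that tend to infinity. By equicontinuity and Lemma~\ref{lem:forget}, a subsequence converges to a pair $(C,\mu)$ defined at all real times. The display shows that first derivatives converge too, off the diagonal. This pair has $C(t,t)=1$, $1\le\mu\le K$ and $|C|+|\nabla C|\le Ke^{-|t-u|}$, and it solves \eqref{eq:C} with $Q=0$ and integrals from $-\infty$. In particular,
\[
(\partial_t+\mu_t)(\partial_u+\mu_u)C=\beta^2C^n+2\delta(t-u)\,.
\]
By dominated convergence, it suffices to show that every such pair equals $(C_*(t-u),\mu_*)$.

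Let $\rho_t=(n-1)\int_t^\infty R(r,t)^{n-1}dr$. Then $1/K\le\rho\le1$ and $\rho'=(n-1)(\mu\rho-1)$. Introduce a new time $\sigma$ by $d\sigma=dt/\rho_t$, and set
\[
k(\sigma_1,\sigma_2)=(\rho_{t_1}\rho_{t_2})^{1/(n-1)}C(t_1,t_2)\,.
\]
Then $(\partial_1+1)(\partial_2+1)k=\beta^2k^n+2k^{(n+1)/2}\delta(\sigma_1-\sigma_2)$. In the variables $S=(\sigma_1+\sigma_2)/2$ and $\tau=\sigma_1-\sigma_2$, this reads
\[
\tfrac14k_{SS}+k_S-k_{\tau\tau}+k=\beta^2k^n\quad(\tau>0)\,,\qquad-k_\tau=k^{(n+1)/2}\quad(\tau=0)\,.
\]
The energy
\[
\mathcal E(S)=\int_0^\infty\Big(\frac{k_S^2}8+\frac{k_\tau^2}2+\frac{k^2}2-\frac{\beta^2k^{n+1}}{n+1}\Big)d\tau-\frac{2}{n+3}\,k(S,0)^{(n+3)/2}
\]
is bounded, and $\mathcal E'=-\int_0^\infty k_S^2\,d\tau$. (This identity needs only the first and the mixed derivatives of $k$ in $\sigma_1,\sigma_2$, which are continuous for $\tau>0$.) Hence all limits of shifts of $k$, as $S\to\pm\infty$, are independent of $S$. They decay in $\tau$ and are positive at $\tau=0$.

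Such a stationary solution has $k_\tau^2=k^2-2\beta^2k^{n+1}/(n+1)$. The boundary condition then forces $k(0)^{n-1}=\mu_*^{-2}$, so it is unique. Therefore $\mathcal E(-\infty)=\mathcal E(+\infty)$, and $k$ itself is this stationary solution. Since $k(S,0)^{n-1}=\rho^2$, we get $\rho\equiv1/\mu_*$. Thus $\mu\equiv\mu_*$ and $C(t,u)=C_*(t-u)$.
\end{proof}

We next study the stationary form of \eqref{eq:L}, in the variable $\tau=t-u$. Put
\[
V=n\beta^2C_*^{n-1}\,,\qquad\cK\psi(\tau)=\int_\tau^\infty e^{-\mu_*(\tau'-\tau)}V(\tau')\psi(\tau')\,d\tau'\,.
\]
The operator $\cK$ is compact on $H^1(\R)$, because multiplication by $V$ is compact from $H^1$ to $L^2$.

\begin{lemma}\label{lem:resolvent}
There is $\epsilon\in(0,\frac12)$ such that for $\Re z\ge-\epsilon$ and $h\in H^1(\R)$, the problem
\begin{equation}\label{eq:resolvent}
(z+\mu_*+\partial_\tau)\psi=\cK\psi-\ell C_*+h\,,\qquad\psi(0)=0
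\end{equation}
has a unique solution $(\psi,\ell)\in H^1\times\mathbb C$. It is analytic in $z$, and $\|\psi\|_{H^1}+|\ell|\le K\|h\|_{H^1}$.
\end{lemma}

\begin{proof}
For $\Re z\ge-\frac12$, the operators $U_z=(z+\mu_*+\partial_\tau)^{-1}$ are uniformly bounded on $H^1$, and they tend strongly to zero as $|z|\to\infty$. Integrating by parts,
\[
(z+\mu_*)(U_zh)(0)=h(0)-\int_0^\infty e^{-(z+\mu_*)\tau}h'(-\tau)\,d\tau\,.
\]
This is at most $K\|h\|_{H^1}$ in absolute value. For $h=C_*$ it is bounded away from zero, since $\int_0^\infty|C_*'|=1$. So the functionals $\ell_z(h)=(U_zh)(0)/(U_zC_*)(0)$ are uniformly bounded. Problem \eqref{eq:resolvent} is equivalent to
\[
\ell=\ell_z(\cK\psi+h)\,,\qquad\psi=U_z(\cK\psi+h-\ell C_*)\,.
\]
This is a Fredholm equation for $\psi$, whose compact part is analytic in $z$ and tends to zero in norm as $|z|\to\infty$. It therefore suffices to show that for $\Re z\ge0$ and $h=0$, the only solution is zero.

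Let $(\psi,\ell)$ be a solution, and set $\chi=e^{z\tau/2}\psi$, $\lambda=\mu_*+z/2$ and $g=\mu_*C_*-C_*'>0$. Applying $\mu_*-\partial_\tau$ to \eqref{eq:resolvent} gives
\[
\mathcal L\chi:=-\chi''+(\lambda^2-V)\chi=-\ell e^{z\tau/2}g\,.
\]
Here $\chi\in C^1$, $\chi(0)=0$, and $\chi,\chi'=O(e^{\Re z|\tau|/2})$. Let $k$ solve $\mathcal Lk=0$ on $[0,\infty)$ with $k\sim e^{-\lambda\tau}$ at infinity. If $z$ is real then $k>0$, by Sturm comparison with $-C_*'$, which is a positive solution for $\lambda=\mu_*$. If $z$ is not real then neither is $\lambda^2$, so $k$ satisfies no real homogeneous boundary condition at zero. In both cases $k(0)\ne0$.

For a function $y$ with the above growth, which may jump at zero, Green's formula on the two half-lines gives
\begin{equation}\label{eq:green}
\int_{\tau\ne0}k(|\tau|)\,\mathcal Ly\,d\tau=k(0)\big(y'(0+)-y'(0-)\big)-k'(0)\big(y(0+)+y(0-)\big)\,.
\end{equation}
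Taking $y=\chi$ yields $\ell D=0$, where $D=\int k(|\tau|)e^{z\tau/2}g(\tau)\,d\tau$. For real $z$ we have $D>0$. For non-real $z$, take
\[
y=e^{z\tau/2}\Big(C_*'+\frac z{n-1}C_*\Big)\,,\qquad\text{for which}\qquad\mathcal Ly=z\Big(\frac z{n-1}-\mu_*\Big)e^{z\tau/2}g\quad(\tau\ne0)\,.
\]
We have $y(0+)+y(0-)=2z/(n-1)$ and $y'(0+)-y'(0-)=-z(n+1)/(n-1)$. So \eqref{eq:green} gives
\[
D=\frac{(n+1)k(0)+2k'(0)}{(n-1)\mu_*-z}\ne0\,.
\]
Hence $\ell=0$. Green's formula on $(0,\infty)$ alone now gives $k(0)\chi'(0)=0$. Thus $\chi$ has zero Cauchy data, and $\psi=0$.
\end{proof}

\begin{lemma}\label{lem:decay}
With $\epsilon$ as in Lemma~\ref{lem:resolvent}, we have $|v_t|\le Ke^{-t}$ and
\[
\int_0^\infty e^{2\epsilon t}\big(\|L(t,\cdot)\|_{H^1}^2+\ell_t^2\big)\,dt\le K\,.
\]
\end{lemma}

\begin{proof}
The equation for $v$ and Lemma~\ref{lem:forget} give
\begin{equation}\label{eq:v}
|v_t|\le Ke^{-t}\Big(1+\int_0^t|\ell_r|\,dr\Big)\,.
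\end{equation}
Let $\psi_t(\tau)=L(t,t-\tau)$. By \eqref{eq:L} and Gronwall's lemma, $\|\psi_t\|_{H^1}\le Ke^{Kt}$. We rewrite \eqref{eq:L} as
\[
(\partial_t+\mu_*+\partial_\tau)\psi_t=\cK\psi_t-\ell_tC_*+h_t\,,\qquad\psi_t(0)=0\,.
\]
The remainder $h_t$ consists of the differences between the coefficients and their limits, and of the terms that contain $\fg_t$ or $v_t$. By Lemmas~\ref{lem:forget} and~\ref{lem:conv} and dominated convergence,
\[
\|h_t\|_{H^1}\le\eta(t)\big(\|\psi_t\|_{H^1}+|\ell_t|\big)+Ke^{-t}|v_t|\,,
\]
where $\eta(t)\to0$ uniformly over tame sequences.

Multiply $(\psi_t,\ell_t)$ by a smooth cutoff that vanishes for $t\le t_0$ and equals one for $t\ge t_0+1$, and take Laplace transforms in $t$. By Lemma~\ref{lem:resolvent} and the Paley--Wiener theorem, the map from the forcing to the solution is causal and bounded on $L^2(e^{2\epsilon t}dt)$. So for all $t_1>t_0$,
\[
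\int_0^{t_1}e^{2\epsilon t}\big(\|\psi_t\|^2_{H^1}+\ell_t^2\big)\,dt\le K_{t_0}+K\int_{t_0}^{t_1}e^{2\epsilon t}\|h_t\|_{H^1}^2\,dt\,.
\]
By \eqref{eq:v}, if $t_0$ is a large enough constant then the last term is at most $K$ plus half the left side. Letting $t_1\to\infty$ proves the integral bound, and \eqref{eq:v} then bounds $v_t$.
\end{proof}

\section{Proof of Proposition~\ref{prop:tame}}\label{sec:posterior}

Fix $T\ge2$, $s\in(0,1]$ and a tame sequence. It suffices to work along a subsequence as in Section~\ref{sec:limit}. We enlarge the observation so that overlaps under the posterior concentrate. With $d=\lfloor\log N\rfloor$, let
\[
Z=\Big(w_T,\ d^{-1/2}(X_{jT/d},w_{jT/d})_{j=1}^d\Big)\,,\qquad Y=\sqrt{s'}\,Z+\zeta\,,\qquad\cO=\sigma(G,X_T,Y)\,,
\]
where $\zeta$ now has i.i.d.\ $\mathcal N(0,1/N)$ coordinates of the appropriate number. A bar over a vector denotes its conditional mean given $\cO$. Set
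\[
\xi_t=|\bar X_t|\,,\qquad\omega_t=|\bar w_t|\,.
\]
For $s'\ge s$ we have $\E\Psi(s)\le\E\omega_T^2$. The derivative of $\E|Z-\bar Z|^2$ in $s'$ is $-N\,\E\|\Cov(Z\mid\cO)\|_\HS^2$. So we can choose $s'\in[s,2s]$, depending on $N$, with $\E\|\Cov(Z\mid\cO)\|^2_\HS\le K_T/(Ns)$.

Let $(X^b,w^b)$, $b=1,2,3$, be independent samples of the trajectory given $\cO$, with noises $\sB^b$ and $\zeta^b$. Together with $G$, each of them has the original law, so the limits of Section~\ref{sec:limit} apply to each. Since $d^2/N\to0$, the choice of $s'$ and continuity in time give, for $b\ne b'$,
\begin{equation}\label{eq:overlap}
\ip{y^b}{\tilde y^{b'}}-\ip{\E[y\mid\cO]}{\E[\tilde y\mid\cO]}\to0\qquad\text{for all }y,\tilde y\in\{X_t,w_t:t\le T\}\,.
\end{equation}
The next lemma says that these samples are nearly orthogonal at most times.

\begin{lemma}\label{lem:times}
For every $\eta>0$ there is $K(\eta)$, independent of $T$ and $s$, such that
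\[
\limsup_{N\to\infty}\P\Big(\int_0^T\xi_t\,dt>\eta T+K(\eta)\Big)\le K_Ts\,.
\]
\end{lemma}

\begin{proof}
Let $N\kappa(t)$ be the relative entropy on $\cF_t$ of the law of the path given $\cO$, with respect to its law given $G$. Write $\mathsf p$ for densities given $G$, using the uniform law on $\S$ as the reference for $X_T$. By Bayes' rule,
\[
N\kappa(T-1)=\E\Big[\log\frac{\mathsf p(X_T\mid X_{T-1})}{\mathsf p(X_T)}\,\Big|\,\cO\Big]+\E\Big[\log\frac{\mathsf p(Y\mid X_{[0,T-1]},X_T)}{\mathsf p(Y\mid X_T)}\,\Big|\,\cO\Big]\,.
\]
We have $\mathsf p(X_T)\ge e^{-N}$ with probability at least $1-e^{-N}$. By Lemma~\ref{lem:basic}(d) and the inequalities of Jensen and Markov, the first term is then at most $KN$ with probability tending to one. The second term is a relative entropy, so it is non-negative. Its mean is a conditional mutual information, which is at most $Ns'\E|Z|^2/2\le K_TsN$. Hence $\kappa(T-1)\le K$, outside an event of probability $K_Ts+o(1)$.

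For $l\le t\le T-1$, Lemma~\ref{lem:basic}(c) and Lemma~\ref{lem:forget} give
\[
\xi_t\le K_l\sqrt{\kappa(t)-\kappa(t-l)}+Ke^{-l}+o(1)\,.
\]
As $\int_l^{T-1}(\kappa(t)-\kappa(t-l))\,dt\le l\,\kappa(T-1)$, outside the exceptional event we get
\[
\int_0^T\xi_t\,dt\le l+1+Ke^{-l}T+K_l\sqrt T+o(1)\,.
\]
It remains to choose $l$ with $Ke^{-l}\le\eta/2$.
\end{proof}

For a constant $\theta>0$ to be chosen, define
\[
W_t=\exp\Big(-\theta\int_0^t|\ip{X^1_u}{X^2_u}|^{1/2}du\Big)\,,\qquad\Omega_t=\ip{w^1_t}{w^2_t}+\int_0^te^{-(t-u)}\ip{w^1_u}{w^2_u}\,du\,.
\]
By \eqref{eq:overlap}, these are asymptotically $\cO$-measurable, with $\xi_u^2$ and $\omega_u^2$ in place of the overlaps. Let $e_t=\|L(t,\cdot)\|_{L^2}+|\ell_t|+e^{-\epsilon t}$. By Lemma~\ref{lem:decay},
\begin{equation}\label{eq:e}
\int_0^\infty e^{\epsilon t/2}(e_t+e_t^2)\,dt\le K\,.
\end{equation}
The following is the key estimate. Although $\sz_t$ may be exponentially large in $t$, its size enters the bound only through the last error term.

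\begin{lemma}\label{lem:tap}
For $t\le T$, with constants that do not depend on $\theta$,
\[
\E\big[W_t\ip{w_t^2}{G\sz^1_t}\big]\le K\,\E\big[W_t\big(\xi_t\Omega_t+e_t(\omega_t+1)\big)\big]+K_T\sqrt s+o(1)\,.
\]
\end{lemma}

\begin{proof}
Since $G^\parallel\sz^1_t=\fg_t+o(1)$ and $|\fg_t|\le Ke^{-t}$, we may replace $G$ by $G^\perp$. Write $\sz^\perp=(I-\Pi)\sz^1_t$. We integrate by parts in $G^\perp$, holding the paths $X^1,X^2$ and the observations $X_T,Y$ fixed. Then $W_t$ is fixed as well, while $w^b$ depends on $G$ through \eqref{eq:w}.

By Girsanov's theorem, the log-likelihood of $(X,Y)$ given $G$ has gradient $NS$ in $G$, where
\[
S=\frac\beta{\sqrt2}\int_0^T(\mathsf T_{X_r}d\sB_r)\otimes\Phi(X_r)+\sqrt{s'}\,(\partial_GZ)^*\zeta\,.
\]
The likelihood of $(X^1,X^2,Y)$ is the product of two such likelihoods, divided by the likelihood of $(X_T,Y)$. The logarithm of the latter has gradient $N\E[S\mid\cO]$. All quantities involved have finite moments, and Gaussian integration by parts gives
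\begin{equation}\label{eq:ibp}
\E\big[W_t\ip{w^2_t}{G^\perp\sz^1_t}\big]=\E\Big[W_t\Big(D+\ip{S^1+S^2-S^3}{w^2_t\otimes\sz^\perp}\Big)\Big]\,.
\end{equation}
Here $D=N^{-1}\sum_{i,\alpha}\partial_{G_{i\alpha}}\big((w^2_t)_i\,\sz^\perp_\alpha\big)$, with $\alpha$ indexing an orthonormal basis of the range of $I-\Pi$.

\smallskip\noindent\emph{The divergence term.} By \eqref{eq:w}, the derivative of $w_t$ in a direction $H$ is
\[
\beta\int_0^tM_{t,u}\Big(H\sz_u-\ip{X_u}{H\Phi(X_u)}w_u-\big(\ip{w_u}{H\Phi(X_u)}+\ip{X_u}{H\sz_u}\big)X_u\Big)du\,.
\]
When the derivative in $D$ falls on $w_t^2$, the term $H\sz_u$ produces the trace of $M_{t,u}$. Every other contribution to $D$, including all those from differentiating $\sz^\perp$, is $N^{-1}$ times the trace of an integral of rank-one operators whose norms have bounded moments. So by \eqref{eq:resp},
\[
D=\beta\int_0^tR(t,u)\ip{\sz^\perp}{\sz^2_u}\,du+o(1)\,.
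\]
Recall that
\[
\ip{\Phi'(x)w}{\Phi'(y)w'}=n\ip xy^{n-1}\ip w{w'}+n(n-1)\ip xy^{n-2}\ip wy\ip x{w'}\,.
\]
With \eqref{eq:overlap}, this gives $|\ip{\sz^1_t}{\sz^2_u}|\le n^2\xi_t\omega_t\omega_u+o(1)$. Also $|\ip{\Pi\sz^1_t}{\sz^2_u}|\le Ke^{-t}+o(1)$, by Lemmas~\ref{lem:forget} and~\ref{lem:decay}. Therefore $D\le K\xi_t\Omega_t+Ke^{-t}+o(1)$.

\smallskip\noindent\emph{The score terms.} The noise $\zeta$ is independent of the path, so
\[
\E|(\partial_GZ)^*\zeta|^2=N^{-1}\E\|\partial_GZ\|_\HS^2\le K_T\,.
\]
The second part of $S$ thus contributes at most $K_T\sqrt s$ to \eqref{eq:ibp}. In the first part we may drop $\mathsf T_{X_r}$, at a cost $O(N^{-1/2})$. We may also replace the integral by a Riemann sum, with an $L^2$ error that vanishes with the mesh, uniformly in $N$. With integrals read as such sums, it remains to bound
\[
I_b=\Big\langle w^2_t,\int_0^T\gamma^b(r)\,d\sB^b_r\Big\rangle\,,\qquad\gamma^b(r)=\ip{\sz^\perp}{\Phi(X^b_r)}\,,\qquad b=1,2,3\,.
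\]
Up to $o(1)$, we have
\begin{align*}
\gamma^1(r)&=nC(t,r)^{n-1}L(t,r)-nQ(t,r)^{n-1}\ip{v_t}{m_r}\,,\\
\gamma^2(r)=\gamma^3(r)&=n\ip{\bar X_t}{\bar X_r}^{n-1}\ip{\bar w_t}{\bar X_r}-nQ(t,r)^{n-1}\ip{v_t}{m_r}\,.
\end{align*}
These are $\cO$-measurable, and $\|\gamma^1\|_{L^2}\le Ke_t$. By Lemma~\ref{lem:forget}, the kernel $C$ has operator norm at most $K$ on $L^2[0,T]$. So by Jensen's inequality,
\[
\int_0^T\ip{\bar w_t}{\bar X_r}^2dr\le\E\Big[\int_0^T\ip{\bar w_t}{X_r}^2dr\,\Big|\,\cO\Big]\le K\omega_t^2+o(1)\,,
\]
and hence $\|\gamma^2\|_{L^2}=\|\gamma^3\|_{L^2}\le K\xi_t\omega_t+Ke^{-t}$.

For $b=1,3$, the vector $w^2_t$ is independent of $\sB^b$ given $\cO$, so in \eqref{eq:ibp} it may be replaced by $\bar w_t$. The increments of $\sB^b$ are asymptotically orthogonal, and so $|\int\gamma\,d\sB^b|\le\|\gamma\|_{L^2}+o(1)$ for any bounded coefficients $\gamma$, random or not. Thus $I_1$ contributes at most $Ke_t\omega_t$, and $I_3$ at most $K\xi_t\omega_t^2+Ke^{-t}\omega_t$.

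For $b=2$ we use the first limit in \eqref{eq:resp}. By Lemma~\ref{lem:decay} we have $|\int_r^t\ell|\le Ke^{-\epsilon r}$, so the derivative of that limit in $u$ has $L^2$ norm at most $Ke^{-\epsilon t}$. Hence $I_2$ contributes at most $Ke^{-\epsilon t}\|\gamma^2\|_{L^2}\le Ke_t(\omega_t+1)$. Adding the contributions proves the lemma.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:tame}}}]
By \eqref{eq:w}, the symmetry between the two samples, \eqref{eq:overlap} and Lemma~\ref{lem:tap},
\[
\frac d{dt}\E[W_t\Omega_t]\le\E\Big[W_t\Big((1-2\mu_t)\omega_t^2-(\Omega_t-\omega_t^2)+(K-\theta)\xi_t\Omega_t+Ke_t(\omega_t+1)\Big)\Big]+K_T\sqrt s+o(1)\,.
\]
Take $\theta=K$. Using $\mu_t\ge1-Ke^{-t}$ and $Ke_t\omega_t\le\frac12\omega_t^2+K^2e_t^2$, we get
\[
\frac d{dt}\E[W_t\Omega_t]\le\Big(-\frac12+Ke^{-t}\Big)\E[W_t\Omega_t]+K(e_t+e_t^2)+K_T\sqrt s+o(1)\,.
\]
The errors are bounded and tend to zero for each $t$. Since $\Omega_0=1$, Gronwall's lemma and \eqref{eq:e} give
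\[
\limsup_{N\to\infty}\E[W_T\,\omega_T^2]\le Ke^{-\epsilon T/2}+K_T\sqrt s\,.
\]
Apply Lemma~\ref{lem:times} with $\eta=\epsilon/(4\theta)$. Outside an event of probability $K_Ts+o(1)$, we have $W_T\ge e^{-\epsilon T/4}/K$. Moreover, $\omega_T\le e^{KT}$ when $\|G\|\le2a$, and the complement of this event contributes $o(1)$. Therefore
\[
\limsup_{N\to\infty}\E\Psi(s)\le\limsup_{N\to\infty}\E\omega_T^2\le Ke^{-\epsilon T/4}+K_T\sqrt s\,,
\]
with constants that do not depend on the tame sequence. Choosing first $T$ large and then $s$ small makes the right side at most $\frac1{10}$.
\end{proof}

\end{document}
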